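\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\chain}[1]{\langle #1\rangle}

\title[Magnitude homology and rewriting systems]{Magnitude homology of
geodetic graphs and length-reducing rewriting systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Madlener and Otto conjectured in 1987 that the groups presented by finite
convergent length-reducing rewriting systems are exactly the plain groups.
We prove this for alphabets closed under inversion, and give counterexamples
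without that hypothesis. Such a rewriting system amounts to a geodetic Cayley
digraph whose second magnitude homology vanishes at large lengths. Our main
theorem is that, for an undirected geodetic graph, this vanishing bounds the
diameter of the blocks. Combined with a theorem of Elder, Gardam, Piggott,
Spriano and Townsend, it also answers Shapiro's question of 1997: a group with
a locally finite geodetic Cayley graph is plain.
\end{abstract}

\maketitle

\section{Introduction}

A length-reducing rewriting system consists of an alphabet and a set of rules
$u\to v$, where $u$ and $v$ are words and $v$ is shorter than $u$. It is
\emph{convergent} if applying rules to a word for as long as possible gives a
result independent of the choices made. A finite system of this kind that
presents a group (as a monoid) solves its word problem in linear time.

The standard examples are the \emph{plain} groups, the free products of
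finitely many finite groups and a free group of finite rank. Diekert~\cite{Die}
showed that every group presented by a finite convergent length-reducing
system is virtually free, and that not every virtually free group occurs.
Madlener and Otto~\cite{MO} conjectured that only the plain groups occur; see
\cite{EP22} for the history. The conjecture is known when the left-hand sides
have length two, by Avenhaus, Madlener and Otto~\cite{AMO}, and when the
right-hand sides have length at most one, by Eisenberg and Piggott~\cite{EiP}.
Elder and Piggott~\cite{EP22,EP23} studied the case in which the alphabet is
closed under inversion, and proved it for left-hand sides of length at most
three.

That case has a geometric counterpart. A graph is \emph{geodetic} if any two
vertices are joined by a unique shortest path~\cite{Ore}. Shapiro~\cite{Sha}
asked whether a group with a locally finite geodetic Cayley graph must be
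plain. The strongest previous result known to us is in the preprint of Elder,
Gardam, Piggott, Spriano and Townsend~\cite{EGPST}: such a group is virtually
free.

These problems can be restated in terms of magnitude homology, defined for graphs by
Hepworth and Willerton~\cite{HW} and for enriched categories by Leinster and
Shulman~\cite{LS}. Its central idea is to grade tuples of points by their total
length and to keep only the faces that preserve length. In the generality
of~\cite{LS} distances need not be symmetric, so the theory applies to the
Cayley digraph of any alphabet. For a geodetic digraph, the group $H_{2,\ell}$
has as a basis the minimal non-geodesic paths of length $\ell$. In a Cayley
digraph these are the indispensable rewriting rules.

Our main theorem (Theorem~\ref{thm:main}) says that \emph{if an undirected
geodetic graph has $H_{2,\ell}=0$ for all $\ell>R+1$, then its blocks have
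diameter at most $2R^2-5R+4$}. No group action or local finiteness is assumed.
The case $R=2$ is the graph-theoretic result of~\cite{EP22}. The proof follows
the \emph{excess} of a chain, its length minus the distance between its
endpoints. Symmetry confines $H_2$ to excess one, apart from backtracks. We use
this to move a $2$-chain along a geodesic in a block, gaining a unit of excess
at every move, while the hypothesis on $H_2$ keeps the excess bounded. Only
homological degree two appears, and once its basis has been identified the
argument is combinatorial.

It follows that the Madlener--Otto conjecture holds for all inverse-closed
systems (Theorem~\ref{thm:plain}). With~\cite{EGPST}, which is used nowhere
else, it also follows that Shapiro's question has a positive answer
(Corollary~\ref{cor:shapiro}). For asymmetric distances the main theorem fails,
and so does the conjecture: the group $S_3*_{C_2}C_4$ is not plain, but it is
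presented by a finite convergent length-reducing system on four letters
(Theorem~\ref{thm:counter} and Example~\ref{eg:counter}).

In section~\ref{sec:mh} we compute $H_2$ of a geodetic digraph, and in
section~\ref{sec:geo} we interpret it geometrically in the symmetric case.
Section~\ref{sec:overlap} contains the main technical step, and
section~\ref{sec:blocks} the main theorem. We turn to groups in
section~\ref{sec:groups} and to the counterexamples in section~\ref{sec:asym}.
Section~\ref{sec:open} lists some remaining questions.

\section{Magnitude homology of geodetic digraphs}\label{sec:mh}

Our \textbf{digraphs} are strongly connected and have no loops or repeated
arcs, but may be infinite. A \textbf{graph} is a digraph in which every arc has
a reverse. A \textbf{path} of length $\ell$ is a sequence
$P=(v_0,\dots,v_\ell)$ with an arc from each vertex to the next; vertices may
repeat. We write $P[i,j]=(v_i,\dots,v_j)$, and denote concatenation by
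juxtaposition. The distance $d(x,y)$ is the least length of a path from $x$ to
$y$, and a path attaining it is a \textbf{geodesic}. Subpaths of geodesics are
geodesics.

\begin{defn}[\cite{HW,LS}]
The \textbf{magnitude complex} of a digraph $X$ has $\MC_{n,\ell}(X)$ free
abelian on the tuples $\chain{x_0,\dots,x_n}$ with $x_{i-1}\ne x_i$ and
$\sum_i d(x_{i-1},x_i)=\ell$. Its differential is
$\sum_{i=1}^{n-1}(-1)^id^i$, where $d^i$ deletes $x_i$ if this preserves $\ell$
and is zero otherwise. Its homology $H_{n,\ell}(X)$ is the \textbf{magnitude
homology} of $X$.
\end{defn}

The differential preserves both length and endpoints. It therefore preserves
the \textbf{excess}
\[
 \exc\chain{x_0,\dots,x_n}=\sum_{i=1}^n d(x_{i-1},x_i)-d(x_0,x_n)\ \ge\ 0 .
\]
A path is a particular kind of tuple, and it has excess zero exactly when it is
a geodesic. By the triangle inequality, deleting entries from either end of a
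tuple does not increase its excess.

\begin{defn}
A digraph is \textbf{geodetic} if for all $x,y$ there is exactly one geodesic
from $x$ to $y$, which we then denote by $[x,y]$. A path is \textbf{critical}
if it is not a geodesic but all its proper subpaths are.
\end{defn}

Every non-geodesic path has a critical subpath, and has at most one critical
initial segment.

\begin{thm}\label{thm:H2}
If $X$ is a geodetic digraph, then $H_{2,\ell}(X)$ is free abelian on the set
of critical paths of length $\ell$.
\end{thm}

\begin{proof}
We may assume $\ell\ge2$. To a generator $\chain{x_0,\dots,x_n}$ associate the
path $[x_0,x_1]\cdots[x_{n-1},x_n]$. By uniqueness of geodesics, each nonzero
face has the same associated path. So $\MC_{*,\ell}(X)$ is a direct sum of
subcomplexes indexed by the paths $P$ of length $\ell$. In degree $n$, the
summand of $P$ has as a basis the sequences $0<t_1<\dots<t_{n-1}<\ell$ that cut
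$P$ into geodesics.

If $P$ is a geodesic, every sequence is allowed. The summand is then a shift of
the augmented chain complex of a nonempty simplex, so it is acyclic.

Otherwise the summand vanishes in degree one. Let $p$ be least with $P[p,\ell]$
a geodesic, and $q$ greatest with $P[0,q]$ a geodesic. The basis in degree two
consists of the $(t)$ with $p\le t\le q$, so we may assume $p\le q$. These
generators are all homologous, since the boundary of $(t,t')$ is $(t)-(t')$
for $p\le t<t'\le q$. If $p>1$ then $(p-1,p)$ has boundary $-(p)$, and if
$q<\ell-1$ then $(q,q+1)$ has boundary $(q)$. In either case $H_2$ of the
summand is zero. The remaining case, $p=1$ and $q=\ell-1$, is exactly that in
which $P$ is critical. There the differences $(t)-(t')$ span all the
boundaries, and $H_2$ of the summand is $\Z$.
\end{proof}

\begin{rmk}
We claim no novelty for Theorem~\ref{thm:H2}. Leinster and Shulman
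\cite[\S4]{LS} describe $H_2$ of a geodetic metric space with no $4$-cuts;
Kaneta and Yoshinaga~\cite{KY} use a splitting of the same kind; and Asao and
Wakatsuki~\cite{AW} treat geodetic spaces in all degrees. Algebraically it is
the beginning of Anick's resolution~\cite{Ani} for a monomial algebra.
\end{rmk}

\section{The geometry of degree two}\label{sec:geo}

From here to the end of section~\ref{sec:blocks}, $X$ is a geodetic
\emph{graph}.

\begin{defn}
An \textbf{isometric cycle} of \textbf{radius} $n\ge1$ is a family of vertices
$C=(v_i)_{i\in\Z/(2n+1)}$, up to rotation and reversal, such that each
$(v_i,\dots,v_{i+n})$ is a geodesic. A path \textbf{lies along} $C$ if it runs
through consecutive $v_i$ in one direction. A path is \textbf{cyclic} if it
lies along some isometric cycle.
\end{defn}

The vertices of $C$ are distinct. A path along $C$ is a geodesic exactly when
its length is at most $n$, and is critical exactly when its length is $n+1$. A
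critical path along $C$ determines $C$, since the rest of $C$ is the geodesic
between its endpoints. Each edge of $C$ has an \textbf{opposite vertex} on $C$,
at distance $n$ from both its ends. Subpaths of cyclic paths are cyclic.

A \textbf{backtrack} is a path $(x,y,x)$; it is critical and has excess two. A
path with no backtrack as a subpath is \textbf{reduced}. The link between
critical paths and isometric cycles goes back to~\cite{EP22}; we include a
proof.

\begin{lem}\label{lem:critical}
A critical path other than a backtrack has excess one and is cyclic.
\end{lem}

\begin{proof}
Let the path be $(v_0,\dots,v_{n+1})$. Suppose $d(v_0,v_{n+1})<n$. Then
$[v_0,v_{n+1}]$ followed by the edge to $v_n$ is the geodesic from $v_0$ to
$v_n$, so $v_{n+1}=v_{n-1}$. The path then contains a backtrack, and being
critical it is one. Hence $d(v_0,v_{n+1})=n$.

Write $[v_{n+1},v_0]=(v_{n+1},\dots,v_{2n+1})$ and read indices modulo $2n+1$.
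Call $i$ \emph{good} if $(v_i,\dots,v_{i+n})$ is a geodesic. We know that $0$,
$1$ and $n+1$ are good. If $n+2$ were not, then $[v_1,v_{n+2}]$ followed by the
edge to $v_{n+1}$ would have length at most $n$, forcing $v_{n+2}=v_n$. But
these vertices are at distances $n-1$ and $n$ from $v_0$. So $n+1$, $n+2$ and
$1$ are good, and this is the original triple shifted by $n+1$. We can repeat
the argument, and since $n+1$ generates $\Z/(2n+1)$, every index is good.
\end{proof}

\begin{cor}\label{cor:radius}
Let $R\ge1$. Then $H_{2,\ell}(X)=0$ for all $\ell>R+1$ if and only if every
isometric cycle in $X$ has radius at most $R$.\qed
\end{cor}

We will use geodeticity mainly through the next two lemmas. The first says that
a path of excess one differs from the geodesic by a single generator of $H_2$.

\begin{lem}\label{lem:one}
Let $P$ be a path of excess one from $x$ to $y$. Then
\[ P=P_1QP_2\qquad\text{and}\qquad [x,y]=P_1Q'P_2, \]
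where $Q$ and $Q'$ are complementary arcs, of lengths $n+1$ and $n$, of an
isometric cycle of some radius $n$.
\end{lem}

\begin{proof}
Take a critical subpath $Q$. Its excess is at most one, so
Lemma~\ref{lem:critical} applies to it. Replacing $Q$ by the complementary arc
$Q'$ gives a path of excess zero.
\end{proof}

\begin{lem}\label{lem:tie}
Let $v\ne w$, and suppose that each of $x$ and $y$ is equidistant from $v$ and
$w$. Then $[x,v][v,y]$ is not a geodesic.
\end{lem}

\begin{proof}
The path $[x,w][w,y]$ has the same length and endpoints, and differs from it in
position $d(x,v)$.
\end{proof}

As a first application, cyclic paths detect cut vertices.

\begin{lem}\label{lem:link}
Let $s$ and $t$ be distinct neighbours of $v$ that are joined by a path
avoiding $v$. Then $(s,v,t)$ is cyclic.
\end{lem}

\begin{proof}
For neighbours $s,t$ of $v$, write $s\sim t$ if $s=t$ or $(s,v,t)$ is cyclic.
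For $x\ne v$, let $\sigma(x)$ be the second vertex of $[v,x]$. We claim that if
$[x,v][v,y]$ is not a geodesic, then $\sigma(x)\sim\sigma(y)$. Indeed, if
$\sigma(x)\ne\sigma(y)$ then this path is reduced. A critical subpath is
therefore cyclic, and it must contain $(\sigma(x),v,\sigma(y))$.

It follows that $\sim$ is transitive. For if $(s,v,w)$ and $(w,v,t)$ lie along
isometric cycles, let $x$ and $y$ be the vertices opposite the edge $vw$ on
these two cycles. Then $\sigma(x)=s$ and $\sigma(y)=t$, so $s\sim t$ by
Lemma~\ref{lem:tie} and the claim.

The claim also gives $\sigma(x)\sim\sigma(y)$ whenever $x,y\ne v$ are adjacent.
Applying this along a path from $s$ to $t$ that avoids $v$ completes the proof.
\end{proof}

\section{Overlapping cycles}\label{sec:overlap}

Suppose a geodesic follows one isometric cycle and then another, with some
overlap, but lies along no single cycle. We show that there is then a third
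cycle. It arrives at the end of the overlap along the \emph{other} side of the
first cycle, and continues along the geodesic.

\begin{thm}\label{thm:exchange}
Let $W=[p,q]$ be a geodesic that is not cyclic. Let $v$ and $w$ be vertices of
$W$, with $v$ before $w$ and $k=d(v,w)\ge1$. Suppose that
\begin{itemize}
\item $[p,w]$ lies along an isometric cycle $C$ of radius $n=d(p,w)$, and
\item $[v,q]$ lies along an isometric cycle $D$ of radius $m=d(v,q)$.
\end{itemize}
Write the other arc of $C$ from $p$ to $w$ as $(x_0,\dots,x_{n+1})$. Then
\[ (x_k,\dots,x_{n+1})\,[w,q] \]
is a cyclic geodesic.
\end{thm}

\begin{proof}
Let $\ell=n+m-k$ be the length of $W$. Write the other arc of $D$ from $q$ to
$v$ as $(y_0,\dots,y_{m+1})$. Note that $W$ does not begin with $(p,x_1)$ and
does not end with $(y_1,q)$. Consider the paths
\begin{align*}
 A&=(x_1,p)\,[p,v]\,(y_{m+1},y_m,\dots,y_1),\\
 B&=(x_1,\dots,x_{n+1})\,[w,q]\,(q,y_1)
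\end{align*}
from $x_1$ to $y_1$. Both have length $\ell+1$, and they are distinct because
$x_0\ne x_2$. So the geodesic $\gamma=[x_1,y_1]$ has length at most $\ell$.

We first show that its length is exactly $\ell$. The path
$(p,x_1)\,\gamma\,(y_1,q)$ differs from $W$ in both its first and its last
edge, so its excess is not zero. If its excess were one, the paths $P_1$ and
$P_2$ of Lemma~\ref{lem:one} would be trivial, and $W$ would be cyclic. So its
excess is at least two, and $\gamma$ has length at least $\ell$. Hence $A$ and
$B$ both have excess one.

Next, $\gamma$ does not begin with $(x_1,p)$. Otherwise the rest of $\gamma$,
followed by $(y_1,q)$, would be a path of length $\ell$ from $p$ to $q$
different from $W$. Symmetrically, $\gamma$ does not end with $(q,y_1)$.

Now apply Lemma~\ref{lem:one} to $A$. Since $A$ and $\gamma$ have different
first edges, we obtain an isometric cycle $F$, of radius $f$ say, made of the
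first $f+1$ edges of $A$ and the first $f$ edges of $\gamma$. The initial
segment $(x_1,p)[p,v]$ of $A$ lies along $C$ and has length $n-k+1\le n$, so it
is a geodesic. Thus $f+1>n-k+1$, and $F$ contains this segment together with
the next edge $vy_m$.

We claim that $\gamma$ does not begin with $(x_1,\dots,x_{k+1})$. Suppose it
does, and consider the path $[v,p]\,(p,x_1)\,\gamma$. Its first
$(n-k+1)+k=n+1$ edges lie along $C$, so they form a critical path. Its first
$(n-k+1)+f$ edges lie along $F$, so its first $f+1$ edges also form a critical
path. These two critical initial segments coincide, and therefore $F=C$. Then
$y_m$ is the neighbour of $v$ on $C$ that does not lie on $[v,p](p,x_1)$, which
is the successor of $v$ on $W$. This is impossible, since $y_m$ and that
successor are the two neighbours of $v$ on $D$. The claim follows.

Finally, apply Lemma~\ref{lem:one} to $B$. Since $B$ and $\gamma$ have
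different last edges, $B=P_1Q$, where $Q$ is critical and cyclic and $P_1$ is
an initial segment of $\gamma$. By the claim, $P_1$ ends at or before $x_k$. So
$(x_k,\dots,x_{n+1})[w,q]$ is a proper subpath of $Q$, and is therefore a
cyclic geodesic.
\end{proof}

\begin{eg}
Subdivide each edge of the complete graph on $\{1,2,3,4\}$ into three edges.
The result is geodetic, and the four triangles become isometric cycles of
radius $4$. Let $W$ run from the neighbour of $2$ on the side $12$, through $2$
and $3$, to the neighbour of $3$ on the side $34$. Then $C$ is the triangle
$123$, $D$ is the triangle $234$, and $k=3$. The path in
Theorem~\ref{thm:exchange} lies along the triangle $134$.
\end{eg}

\section{Magnitude homology bounds the blocks}\label{sec:blocks}

A \textbf{block} of a graph is a maximal connected subgraph with no cut vertex
of its own. A geodesic between two vertices of a block stays in that block. Fix
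a geodesic
\[ L=(u_0,\dots,u_N),\qquad N\ge2, \]
in a block of $X$. By Lemma~\ref{lem:link}, $L[b-1,b+1]$ is cyclic whenever
$1\le b<N$. For such $b$, put
\[ b^+=\max\{\,j\le N: L[b-1,j]\text{ is cyclic}\,\}\ >\ b. \]

\begin{defn}
An \textbf{arch at $b$} is an isometric cycle $C$, together with a neighbour
$c$ of $u_b$, such that
\begin{enumerate}
\item[(A1)] $(c,u_b)\,L[b,b^+]$ is a geodesic lying along $C$, and
\item[(A2)] if $b^+<N$, then $(c,u_b)\,L[b,b^++1]$ is not cyclic.
\end{enumerate}
Its \textbf{apex} is the vertex $z$ of $C$ opposite the edge $u_bu_{b+1}$. Its
\textbf{excess} is that of the $2$-chain $\chain{u_0,u_b,z}$. If $C$ has radius
$n$, this is $b+n-d(u_0,z)$.
\end{defn}

\begin{lem}\label{lem:ends}
There is an arch at $1$ of excess $2$. An arch of radius $n$ has excess at most
$2n-2$.
\end{lem}

\begin{proof}
For the first statement, take $c=u_0$ and any isometric cycle along which
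$L[0,1^+]$ lies. If its radius is $n$, then $d(u_0,z)=n-1$.

For the second, the path $[u_0,z][z,u_{b+1}]$ does not end with the edge
$u_bu_{b+1}$. It is therefore longer than $L[0,b+1]$, so $d(u_0,z)+n\ge b+2$.
\end{proof}

\begin{lem}\label{lem:step}
Suppose there is an arch at $b$ of excess $e$, and that $b^+<N$. Then there is
an arch at $b^+$ of excess at least $e+1$.
\end{lem}

\begin{proof}
Let the given arch be $(C,c)$, with radius $n$ and apex $z$. Write $b'=b^+$,
$b''=(b')^+$ and $r=b'-b$. By (A1) we have $r<n$.

Let $a$ be least such that $L[a,b'']$ is cyclic, and let $D$ be an isometric
cycle along which this path lies, of radius $m\ge b''-a$. By definition of
$b''$ we have $a\le b'-1$. Also $a\ge b$, since $L[b-1,b'+1]$ is not cyclic.
Thus $k=b'-a$ satisfies
\[ 1\le k\le r . \]
Orient $C$ and $D$ so as to agree with $L[a,b']$. Let $p$ be the vertex $n$
steps before $u_{b'}$ on $C$, and $q$ the vertex $m$ steps after $u_a$ on $D$.
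Let $W$ be the path that follows $C$ from $p$ to $u_{b'}$ and then $D$ from
$u_{b'}$ to $q$. It is covered by the geodesics $[p,u_{b'}]$ and $[u_a,q]$,
which overlap in $k\ge1$ edges, so it is reduced. It contains
$(c,u_b)L[b,b'']$.

\smallskip
\emph{The path $W$ is a geodesic and is not cyclic.}
Let $S$ be a cyclic subpath of $W$ that begins strictly before the segment
$L[a,b']$ and ends strictly after it. By (A2), $S$ cannot begin before $u_b$.
So it begins at some $u_i$ with $b\le i<a$. By minimality of $a$, it must then
end before $u_{b''}$. Hence $S$ is a subpath of $L[b,b'']$.

In particular $S\ne W$, so $W$ is not cyclic. A critical subpath of $W$ would
be cyclic by Lemma~\ref{lem:critical}, and would be contained in neither of the
two covering geodesics. It would thus be such an $S$, which is absurd because
$L$ is a geodesic. So $W$ is a geodesic.

\smallskip
\emph{The new arch.}
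Write the other arc of $C$ from $p$ to $u_{b'}$ as $(x_0,\dots,x_{n+1})$. By
Theorem~\ref{thm:exchange}, the path
\begin{equation}\label{eq:new}
 (x_k,\dots,x_n,u_{b'})\,[u_{b'},q]
\end{equation}
is a geodesic lying along an isometric cycle $C'$. It contains
$(x_n,u_{b'})L[b',b'']$, so $(C',x_n)$ satisfies (A1) at $b'$.

Suppose that (A2) fails, so that $b''<N$ and $(x_n,u_{b'})L[b',b''+1]$ lies
along an isometric cycle $F$. Let $y$ be the vertex of $F$ opposite the edge
$x_nu_{b'}$. The vertex of $C$ opposite the same edge is $p$. By
Lemma~\ref{lem:tie}, the path $[p,u_{b'}][u_{b'},y]$ is not a geodesic. At
$u_{b'}$ it follows $L[b'-1,b'+1]$, so it is reduced, and it has a cyclic
critical subpath $S$ containing that segment.

Beyond $u_{b'}$, the path $S$ follows $F$, which agrees with $L$ as far as
$u_{b''+1}$. Since $L[b'-1,b''+1]$ is not cyclic, $S$ ends at or before
$u_{b''}$. But then $S$ is a subpath of the geodesic $W$, a contradiction. So
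$(C',x_n)$ is an arch at $b'$.

\smallskip
\emph{Its excess.}
The old apex $z$ is $n$ steps before $u_b$ on $C$, and hence $r$ steps before
$p$. That is, $z=x_r$. Since $k\le r<n$, the vertex $z$ lies on the
geodesic~\eqref{eq:new}, at distance $n+1-r$ from $u_{b'}$. The new apex $z'$
is the endpoint of the longest geodesic along $C'$ that begins with
$(u_{b'},x_n)$. So $z$ lies on $[u_{b'},z']$, and the triangle inequality
$d(u_0,z')\le d(u_0,z)+d(z,z')$ gives
\[
 \exc\chain{u_0,u_{b'},z'}\ \ge\ \exc\chain{u_0,u_{b'},z}
 =(b+r)+(n+1-r)-d(u_0,z)=e+1. \qedhere
\]
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $X$ be a geodetic graph and $R\ge1$ an integer, and suppose that
$H_{2,\ell}(X)=0$ for all $\ell>R+1$. Then every block of $X$ has diameter at
most $2R^2-5R+4$.
\end{thm}

\begin{proof}
The bound is at least $1$, so consider a geodesic $L$ of length $N\ge2$ in a
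block. Put $b_0=1$ and $b_{i+1}=b_i^+$, stopping when $b_J=N$. By
Lemmas~\ref{lem:ends} and~\ref{lem:step}, there is an arch at $b_{J-1}$ of
excess at least $J+1$. Every isometric cycle has radius at most $R$ by
Corollary~\ref{cor:radius}, so Lemma~\ref{lem:ends} gives $J+1\le2R-2$.

Each $L[b_i-1,b_{i+1}]$ is a cyclic geodesic, so $b_{i+1}-b_i\le R-1$. Hence
\[ N\le1+(2R-3)(R-1)=2R^2-5R+4. \qedhere \]
\end{proof}

Conversely, an isometric cycle lies in a single block. So we have:

\begin{cor}
A geodetic graph has blocks of bounded diameter if and only if $H_{2,\ell}$
vanishes for all large $\ell$.\qed
\end{cor}

For $R=1$ and $R=2$ the bound in Theorem~\ref{thm:main} is $1$ and $2$, and is
attained by the triangle and the pentagon.

\section{Rewriting systems and plain groups}\label{sec:groups}

Let $G$ be a group and $\Sigma$ a finite alphabet, with a surjective monoid
homomorphism $\Sigma^*\to G$. Let $T$ be a set of length-reducing rules that
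hold in $G$. A word is \textbf{irreducible} if it contains no left-hand side of
$T$. Every word can be rewritten to an irreducible one. Hence $(\Sigma,T)$ is
convergent and presents $G$ if and only if each element of $G$ is represented
by exactly one irreducible word. The system is \textbf{inverse-closed} if the
image of $\Sigma$ in $G$ is closed under inversion.

For a finite set $S\subseteq G\setminus\{1\}$ generating $G$ as a monoid, the
digraph $\Cay(G,S)$ has vertex set $G$ and arcs $g\to gs$ for $s\in S$. It is a
graph exactly when $S=S^{-1}$. The familiar translation between rewriting
systems and Cayley graphs (see~\cite{EP22}) takes the following form.

\begin{lem}\label{lem:dictionary}
A group $G$ is presented by a finite convergent length-reducing system if and
only if, for some $S$ as above, $\Cay(G,S)$ is geodetic and has $H_{2,\ell}=0$
for all large $\ell$. The same holds for inverse-closed systems and sets with
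$S=S^{-1}$.
\end{lem}

\begin{proof}
Suppose we are given such a system. Shortest words are irreducible, so the
irreducible word representing an element is its unique shortest word. In
particular, letters representing $1$ occur in no shortest word, and the other
letters represent distinct elements, forming a set $S$. Thus $\Cay(G,S)$ is
geodetic. The label of a critical path is reducible but has no reducible proper
subword, so it is a left-hand side. By Theorem~\ref{thm:H2}, $H_{2,\ell}$
vanishes once $\ell$ exceeds the lengths of all left-hand sides.

Conversely, given such an $S$, Theorem~\ref{thm:H2} shows that only finitely
many words label critical paths. Take the rules that replace each of them by
the shortest word for the same element. The irreducible words are then the
labels of geodesics, and there is one for each element.
\end{proof}

\begin{thm}\label{thm:plain}
The following are equivalent for a group $G$.
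\begin{enumerate}
\item $G$ is plain.
\item $G$ is presented by an inverse-closed finite convergent length-reducing
rewriting system.
\item $G$ is hyperbolic, and $\Cay(G,S)$ is geodetic for some finite
$S=S^{-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(3) is standard. Let $S$ consist of the nontrivial elements of
the finite factors, together with a basis of the free factor and its inverses.
By the normal form for free products, the blocks of $\Cay(G,S)$ are complete
graphs, so it is geodetic and hyperbolic.

(3)$\Rightarrow$(2). An isometric cycle $(v_i)$ of radius $n$ is a geodesic
triangle with corners $v_0$, $v_n$ and $v_{n+1}$. The vertex
$v_{\lfloor n/2\rfloor}$ is at distance $\lfloor n/2\rfloor$ from the union of
the other two sides, so hyperbolicity bounds $n$. Now apply
Corollary~\ref{cor:radius} and Lemma~\ref{lem:dictionary}.

(2)$\Rightarrow$(1). By Lemma~\ref{lem:dictionary} and Theorem~\ref{thm:main},
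$G$ has a locally finite Cayley graph $X$ whose blocks have bounded diameter,
and so are finite. Form the bipartite graph whose nodes are the vertices and
the blocks of $X$, with each vertex joined to the blocks containing it. This is
a tree, and $G$ acts on it without inversions and with finitely many orbits of
edges. Since $G$ acts freely on the vertices of $X$, the edge stabilizers are
trivial and the node stabilizers are finite. By the structure theorem of
Bass--Serre theory~\cite[I.5.4]{Ser}, $G$ is the fundamental group of a finite
graph of finite groups with trivial edge groups. That is, $G$ is plain.
\end{proof}

The main theorem of~\cite{EGPST} states that a connected, locally finite
geodetic graph whose automorphism group has finitely many orbits of vertices is
quasi-isometric to a tree. Such a graph is hyperbolic, so that hypothesis can be
dropped from~(3). This answers Shapiro's question.

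\begin{cor}\label{cor:shapiro}
A group has a geodetic Cayley graph with respect to some finite generating set
$S=S^{-1}$ if and only if it is plain.\qed
\end{cor}

\section{Asymmetric distances}\label{sec:asym}

Theorem~\ref{thm:H2} and Lemma~\ref{lem:dictionary} hold for all digraphs, but
Lemma~\ref{lem:critical} needs symmetry. We now show that the Madlener--Otto
conjecture needs it too.

Let $q\ge3$ be a prime power, and let $A$ be the group of invertible affine
transformations of the field $\F_q$. Let $K\cong\F_q^\times$ be the stabilizer
of $0$, and let $\tau$ be the involution $x\mapsto1-x$. For
$c\in K\setminus\{1\}$, direct calculation gives
\begin{equation}\label{eq:affine}
 \tau c\tau=\alpha(c)\,\tau\,\beta(c),\qquad\text{where }\
 \alpha(c)=1-c\ \text{ and }\ \beta(c)=\frac{c}{c-1}
\end{equation}
are regarded as elements of $K$. Let $M$ be any finite group containing $K$ as
a proper subgroup.

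\begin{thm}\label{thm:counter}
The group $G=A*_KM$ is not plain. It is presented by the finite convergent
length-reducing system with letters $a_g$ for $g\in M$ and rules
\[
 a_1a_1\to\varepsilon,\qquad
 a_ga_1a_h\to a_{gh},\qquad
 a_ga_ca_h\to a_{g\alpha(c)}\,a_{\beta(c)h},
\]
where $g,h\in M$, $c\in K\setminus\{1\}$, and $\varepsilon$ is the empty word.
\end{thm}

\begin{proof}
Send $a_g$ to $\tau g$. The rules hold in $G$ by~\eqref{eq:affine} and the
relation $\tau^2=1$.

The set $\{1\}\cup K\tau$ represents the left cosets of $K$ in $A$, since
$c\tau$ sends $0$ to $c$. Choose a set $U\ni1$ representing the left cosets of
$K$ in $M$. By the normal form theorem for amalgams~\cite[I.1.2]{Ser}, each
element of $G$ has a unique expression
\[ u_1(c_1\tau)\,u_2(c_2\tau)\cdots u_{k-1}(c_{k-1}\tau)\,u_kc_k \]
with $k\ge1$, $u_i\in U$, $c_i\in K$, and $u_i\ne1$ for $1<i<k$. Put
$g_i=u_ic_i$ and multiply on the left by $\tau$. We find that each element of
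$G$ is represented by exactly one word
\[ a_{g_1}\cdots a_{g_k}\qquad\text{with }k\ge1
   \text{ and }g_i\notin K\text{ for }1<i<k. \]
For the identity element this word is $a_1a_1$. The irreducible words are
precisely the words in this list, with $a_1a_1$ replaced by $\varepsilon$. So
the system is convergent and presents $G$.

A plain group acts on a tree with finite vertex stabilizers and trivial edge
stabilizers. In such an action, every finite subgroup fixes a vertex, and a
nontrivial element fixes at most one. So in a plain group, two finite subgroups
with nontrivial intersection generate a finite subgroup. But $A$ and $M$ meet
in $K\ne1$ and generate the infinite group $G$.
\end{proof}

\begin{eg}\label{eg:counter}
Take $q=3$ and $M=\Z/4$, now written additively. Then $G=S_3*_{C_2}C_4$, the
letters are $a_0,a_1,a_2,a_3$, and the rules are
\[
 a_0a_0\to\varepsilon,\qquad a_ia_0a_j\to a_{i+j},\qquad
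 a_ia_2a_j\to a_{i+2}\,a_{j+2}\qquad(i,j\in\Z/4).
\]
\end{eg}

In these systems the left-hand sides have length at most three and the
right-hand sides have length at most two. By~\cite{AMO} and~\cite{EiP}, neither
bound can be lowered in a counterexample.

\begin{rmk}
The construction has a geometric source. The group $G$ acts on a graph with
vertex set $G/M$ whose blocks are complete graphs on $q$ vertices, and the
action on oriented edges is free and transitive. The Cayley digraph above is
the line digraph of that graph. Passing to line digraphs is a classical way of
enlarging a digraph while keeping control of its shortest paths~\cite{FYA}, and
it preserves geodeticity. The resulting digraph has $H_{2,\ell}=0$ for
$\ell>3$. Its underlying graph nevertheless has an infinite block, since
otherwise the proof of Theorem~\ref{thm:plain} would show that $G$ is plain.
\end{rmk}

\section{Open problems}\label{sec:open}

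\begin{enumerate}
\item Which groups are presented by finite convergent length-reducing systems?
By Theorem~\ref{thm:counter} and~\cite{Die}, the class lies strictly between
the plain groups and the virtually free groups. Does it contain every finitely
generated virtually free group in which nontrivial torsion elements have finite
centralizers?
\item Can the bound in Theorem~\ref{thm:main} be made linear in $R$? Odd cycles
show that it cannot be less than $R$.
\item Is there a structure theorem for geodetic digraphs with $H_{2,\ell}=0$
for large $\ell$ that accounts for line digraphs as well as blocks?
\item Which finite geodetic graphs occur as blocks of geodetic Cayley graphs?
\end{enumerate}

\end{document}
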